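\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newcommand{\Hc}{\mathcal{H}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vph}{\varphi}
\newcommand{\vth}{\vartheta}
\newcommand{\ep}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\slim}{s-lim}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{asu}{Assumption}
\renewcommand{\theasu}{\Roman{asu}}
\setlist[itemize]{leftmargin=2.5em}

\begin{document}

\title[Asymptotic completeness vs charge conservation]
{Asymptotic completeness vs charge conservation:\\
scattering of $N$ particles with non-abelian Coulomb forces}
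\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ quantum particles with internal degrees of freedom and
matrix-valued pair potentials $V_{ij}$ with Coulomb tails
$Q_{ij}/|x_i-x_j|$. The matrices $Q_{ij}$ need not commute. If the charges
are conserved, in the sense that $[Q_{ik}+Q_{jk},V_{ij}]=0$, we prove for
every $N$ that the wave operators with a matrix Dollard phase exist and are
complete. This covers the colour Coulomb interaction for any compact group.
We then show that without conservation the Coulomb completeness theorem is
false. Three particles with pure Coulomb forces in two pairs, and a smooth
potential of size $|x|^{-2}\log^{16}|x|$ in the third, can have an additional
scattering channel, in which a pair separates like a small power of time.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

Asymptotic completeness says that every state of an $N$-particle system
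breaks up, at large times, into bound clusters moving apart with constant
velocities. For scalar short-range potentials this is a theorem of Sigal and
Soffer \cite{ss87}, with simpler proofs by Graf \cite{gra90} and Yafaev
\cite{yaf93}. For Coulomb forces the free motion has to be corrected by the
logarithmic phase of Dollard \cite{dol64}. After the work of Enss on three
particles \cite{ens85}, long-range completeness for all $N$ was obtained by
Derezi\'nski \cite{der93}, for potentials of order $|x|^{-\mu}$ with
$\mu>\sqrt3-1$, and by Sigal and Soffer \cite{ss94} in a range which includes
$\mu=1$.\footnote{The monograph \cite{dg97} contains a full account.} Yafaev
\cite{yaf96} showed that completeness may fail for $\mu<\frac12$.

These long-range theorems concern scalar potentials. If the particles carry
spin, isospin or colour, the product of two charges becomes a matrix
$Q_{ij}$. The basic example is the colour Coulomb interaction
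\begin{equation}\label{colour}
 \sum_{i<j}\frac{T_i\cdot T_j}{|x_i-x_j|}\,,
\end{equation}
where $T_i$ are the generators of a compact group acting on the $i$-th
particle. For short-range forces matrices cause no difficulty. In the
long-range case they affect an essential step. A cluster feels the distant
particles through a potential of size $1/t$, which is almost constant across
the cluster. A scalar potential of this kind is removed by a phase. A matrix
potential may drive transitions between the internal states of the cluster,
at a rate which is not integrable in time. We are not aware of an earlier
answer to the question whether the Coulomb completeness theorem holds for
such systems.

We show that the answer depends on charge conservation. Suppose that the
force between two particles commutes with their total Coulomb coupling to any
third one. Then the long-range interaction of the clusters is removed by a
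velocity-dependent rotation of the internal space, and the corresponding wave
operators are complete (Theorem \ref{main}). There is no restriction on the
number of particles, on the strength of the coupling, or on the spectra of
the subsystems. In particular, the theorem applies to \eqref{colour}.

If conservation is violated, even by a short-range force only, completeness
can fail (Theorem \ref{fail}). We construct a pair potential with a chain of
states of almost zero energy, the $n$-th of them of radius $e^n$. The field
of a receding third particle makes the pair hop along this chain, with
$\log t$ playing the role of time. The radius of the pair then grows like a
small power of $t$, so that the pair is neither bound nor free. Thus for
general matrix potentials completeness already fails at $\mu=1$.

The analytic part of the positive result follows the scalar theory. The
convex observables are due to Graf and Yafaev, and the asymptotic velocity
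and the bound on the size of the clusters to Derezi\'nski. As the quoted
theorems do not apply to our operators, we give the proofs, in a form
shortened by the restriction to Coulomb decay. In the negative result, the
idea of letting a distant particle steer a pair near its threshold goes back
to \cite{yaf96}. The hopping mechanism is different from the one used there,
and has no scalar counterpart at Coulomb decay.

The article is organized in the following way. Section \ref{system} defines
the system. Section \ref{evol} introduces a class of auxiliary evolutions,
and Section \ref{veloc} constructs their asymptotic velocity. In Section
\ref{size} we show that a cluster is small enough to be treated as a point by
the other clusters. Completeness is proved in Section \ref{scattering}, and
the counterexample is given in Section \ref{newch}, which is independent of
Sections \ref{evol}--\ref{size}. Section \ref{disc} comments on the scope of
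the results. Four technical constructions are placed in the Appendix.

\section{The system and its charges}\label{system}

We consider $N\geq2$ particles in $\mR^3$, with masses $m_i$ and
finite-dimensional internal Hilbert spaces $E_i$. Let
$E=E_1\otimes\ldots\otimes E_N$, and let
$X=\{x\in\mR^{3N}\mid\sum m_ix_i=0\}$, with the norm given by
$|x|^2=\sum m_i|x_i|^2$. We put $\Hc=L^2(X;E)$, denote by $\Hc^k$ the
corresponding Sobolev spaces, and write $p=-i\n$ and
$\langle x\rangle=(1+|x|^2)^{1/2}$. The Hamiltonian is
\begin{equation*}
 H=\tfrac12p^2+\sum_{i<j}V_{ij}(x_i-x_j)\,,
\end{equation*}
where $V_{ij}(z)$ is a hermitian operator on $E_i\otimes E_j$, extended by
the identity to $E$. The following is assumed throughout.

\begin{asu}\label{decay}
The functions $V_{ij}$ are of class $C^1$ on $\mR^3\setminus\{0\}$, and
\begin{equation*}
 |V_{ij}(z)|+|z||\n V_{ij}(z)|\leq C|z|^{-1}\,.
\end{equation*}
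Moreover, there are $\ep>0$ and hermitian operators $Q_{ij}=Q_{ji}$ on
$E_i\otimes E_j$ such that
\begin{equation*}
 \big|V_{ij}(z)-|z|^{-1}Q_{ij}\big|\leq C|z|^{-1-\ep}\qquad\text{for}\quad|z|\geq1\,.
\end{equation*}
\end{asu}

Then $H$ is self-adjoint on $\Hc^2$. For a partition $a$ of the particles
into clusters, let $X_a$ be the subspace on which $x_i=x_j$ for all $i,j$ in
the same cluster, and let $X^a$ be its orthogonal complement. Accordingly,
$x=x_a+x^a$ and $p=p_a+p^a$. Let $Y_a$ be the open set on which $x_i\neq x_j$
for all $i,j$ in different clusters, and let $Z_a=X_a\cap Y_a$. The sets
$Z_a$ are disjoint and cover $X$. We put
\begin{equation*}
 H^a=\tfrac12(p^a)^2+\sum_{(ij)\subset a}V_{ij}\,,\qquad H_a=\tfrac12p_a^2+H^a\,,
\end{equation*}
where the sum runs over the pairs contained in a cluster. The projection onto
the closed span of the eigenvectors of $H^a$ in $L^2(X^a;E)$, and its
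extension to $\Hc$, are denoted by $\Pi_a$. The long-range interaction of the
clusters is
\begin{equation*}
 I_a(y)=\sum_{(ij)\not\subset a}\frac{Q_{ij}}{|y_i-y_j|}\,,\qquad y\in Y_a\,.
\end{equation*}

Charge conservation is the following condition. It will not be used before
Section \ref{scattering}.

\begin{asu}\label{cons}
For all distinct $i,j,k$ with $i<j$, and all $z\neq0$,
\begin{equation*}
 [Q_{ik}+Q_{jk},V_{ij}(z)]=0\,.
\end{equation*}
\end{asu}

Suppose that a compact Lie group acts unitarily on each $E_i$, with
generators $T_i^\alpha$ corresponding to a basis of the Lie algebra which is
orthonormal for an invariant scalar product. Let each $V_{ij}(z)$ be
invariant, and let $Q_{ij}=\gamma\sum_\alpha T_i^\alpha T_j^\alpha$ with
$\gamma\in\mR$. Then Assumption \ref{cons} holds, because $V_{ij}(z)$
commutes with $T_i^\alpha+T_j^\alpha$.\footnote{For pure Coulomb potentials,
Assumption \ref{cons} reduces to the infinitesimal braid relations known from
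the theory of the Knizhnik--Zamolodchikov connection \cite{koh87}.}

For $y\in Z_a$ the matrix $I_a(y)$ is a linear combination of the sums
$\sum_{i\in\mathcal C,\,k\in\mathcal C'}Q_{ik}$, where $\mathcal C$ and
$\mathcal C'$ are different clusters. Hence Assumption \ref{cons} implies
\begin{equation}\label{comm}
 [I_a(y),H^a]=0\qquad\text{for}\quad y\in Z_a\,.
\end{equation}

\section{Evolutions and convex observables}\label{evol}

By an \emph{evolution of type $a$} we mean the propagator $U(t)$, $t\geq1$,
$U(1)=\1$, of a Hamiltonian $H(t)=H_a+W(t,x)$, where $W$ is a bounded
hermitian matrix function of class $C^1$ with
\begin{equation*}
 |\n W|+|\p_tW|\leq Ct^{-2}\,.
\end{equation*}
The evolution $e^{-i(t-1)H}$ is included, with the one-cluster partition. We
write $\psi_t=U(t)\psi$. The derivative of $U^*H(t)U$ is $U^*(\p_tW)U$, which
is integrable in norm. Therefore $U(t)$ and $U(t)^*$ are uniformly bounded on
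$\Hc^2$, and by interpolation on $\Hc^1$. It follows that
\begin{equation}\label{ball}
 \||x|\psi_t\|\leq C(\psi)\,t\qquad\text{for}\quad
 \psi\in\mathcal D=\{\psi\in\Hc^2\mid|x|\psi\in\Hc\}\,.
\end{equation}

The Heisenberg derivative $\D\Phi=\p_t\Phi+i[H(t),\Phi]$ is understood as a
form on $\Hc^2$. A family of forms is \emph{negligible} if its norm on
$\Hc^2$ is $O(t^{-1-c})$ for some $c>0$. A family of operators $S(t)$,
possibly with several components, is \emph{smooth} for $U$ if
\begin{equation*}
 \int_1^\infty\|S(t)\psi_t\|^2dt\leq C\|\psi\|_{\Hc^2}^2\,.
\end{equation*}
A family of forms is \emph{integrable} for $U$ if it is a finite sum of a
negligible term and of terms $S^*\beta S$, with $S$ smooth and $\beta(t)$
uniformly bounded. We use the following version of the method of Cook and
Kato.

\begin{lem}\label{cook}
(i) If $\Phi(t)$ is a uniformly bounded form on $\Hc^2$, and
$\Rp\D\Phi\geq S^*S$ up to an integrable term, then $S$ is smooth.

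(ii) Let $\Phi(t)$ be uniformly bounded from $\Hc^2$ to $\Hc^1$. Suppose that
$\p_t\Phi+iH_2(t)\Phi-i\Phi H_1(t)$ is integrable for both evolutions $U_1$
and $U_2$, with the same decomposition. Then $U_2(t)^*\Phi(t)U_1(t)\psi$
converges in $\Hc$ for each $\psi\in\Hc^2$.
\end{lem}
\begin{proof}
For (i), integrate the derivative of $\Rp(\psi_t,\Phi\psi_t)$. For (ii),
integrate the derivative of $(U_2\phi,\Phi U_1\psi)$ over $[T,T']$. By the
Schwarz inequality the result is $o(1)\|\phi\|_{\Hc^2}$ as $T\to\infty$,
uniformly in $\phi$ and $T'$. So the vectors in question converge in
$\Hc^{-2}$. Being bounded in $\Hc^1$, they converge in $\Hc$.
\end{proof}

Our observables are built from scalar functions. If $G_t=t^\delta g(y)$ with
$y=x/t^\delta$, then
\begin{align}
 \D G_t&=\tfrac12(\n g\cdot p+p\cdot\n g)+\delta t^{\delta-1}(g-y\cdot\n g)\,,\label{D1}\\
 \D^2G_t&=t^{-\delta}\,\pi\cdot g''\pi-\tfrac14t^{-3\delta}\Delta^2g
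 +\delta(\delta-1)t^{\delta-2}(g-y\cdot\n g)-\n g\cdot\n\mathcal V\,,\label{D2}
\end{align}
where $\pi=p-\delta x/t$ and $\mathcal V=H(t)-\frac12p^2$. Matrices appear
only in the last term.

We call a smooth function $g$ on $X$ \emph{flat} if there is $c>0$ such that,
for each partition $b$, one has $g(x)=g(x_b)$ whenever $|x^b|\leq c$. The
next lemma, proved in Appendix \ref{appr}, supplies a flat convex
approximation of $|x|$.

\begin{lem}\label{graf}
There is a smooth convex function $r(x)\geq|x|$ on $X$ such that:
\begin{itemize}
\item[(A)] $\p^\alpha(x\cdot\n)^k(r-\langle x\rangle)=O(\langle x\rangle^{-1})$
 for all $\alpha$ and $k$;
\item[(B)] $r(x)=r(x_b)$ if $|x^b|\leq1$;
\item[(C)] if $y\in Z_b$ and $\la$ is sufficiently large, then $r''(\la y)$
 is positive definite on $X_b$.
\end{itemize}
\end{lem}

By (A), the functions $\n r$, $r-x\cdot\n r$, $r''x$ and $x\cdot r''x$ are
bounded together with all their derivatives.

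\section{Asymptotic velocity}\label{veloc}

\begin{pr}\label{vel}
For each evolution $U$ there is a vector $P$ of commuting self-adjoint
operators such that
\begin{equation}\label{defP}
 g(P)=\slim_{t\to\infty}U(t)^*g(x/t)U(t)
\end{equation}
for all continuous $g$ vanishing at infinity. For a compact $K\subset X$
denote $\Hc_U(K)=\Ran\1_K(P)$. Then:
\begin{itemize}
\item[(A)] $\Hc_U(K)\cap\Hc^2$ is dense in $\Hc_U(K)$.
\item[(B)] If the potentials of $H_1(t)$ and $H_2(t)$ coincide for $x/t$ in a
 fixed neighborhood of $K$, then $U_2(t)^*U_1(t)$ converges strongly on
 $\Hc_{U_1}(K)$ to a unitary map onto $\Hc_{U_2}(K)$.
\end{itemize}
\end{pr}

Note that $\psi\in\Hc_U(K)$ if and only if the distance of $x/t$ from $K$
tends to zero in probability in the state $\psi_t$.

\begin{proof}
Let $g$ be real, flat and compactly supported. Near a point $y\in Z_b$ both
$g$ and $r(\la\,\cdot)$ depend only on $x_b$. By Lemma \ref{graf} (C) and
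compactness, there is a finite positive combination $R$ of the functions
$r(\la\,\cdot)$ with $\pm g''\leq R''$ everywhere. Thus
$g''=(R'')^{1/2}\beta(R'')^{1/2}$ with $|\beta|\leq1$.

We use \eqref{D2} with $\delta=1$. By flatness, $\n R(x/t)\cdot\n V_{ij}$
vanishes unless $|x_i-x_j|\geq ct$, and the same holds for $g$. So all terms
of \eqref{D2} but the first are $O(t^{-2})$. Lemma \ref{cook} (i), applied to
$\D(tR(x/t))$, shows that $t^{-1/2}R''(x/t)^{1/2}\pi$ is smooth for every
evolution. Hence $\D^2G_t$ is integrable for $G_t=tg(x/t)$.

Suppose that the two potentials coincide on the support of $G_t$. By Lemma
\ref{cook} (ii), the vector $U_2^*(\D G_t)U_1\psi$ converges for
$\psi\in\Hc^2$. It is the derivative of $U_2^*G_tU_1\psi$. Integrating and
dividing by $t$, we obtain the existence of
\begin{equation}\label{ds}
 \slim_{t\to\infty}U_2(t)^*g(x/t)U_1(t)\,.
\end{equation}

The vector field $\Gamma=r\n r$ is flat, and $\Gamma(x)-x$ is bounded.
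Therefore, for any $g\in C_0^\infty(X)$, the functions
$g(\la^{-1}\Gamma(\la x))$ are flat and tend to $g$ uniformly as
$\la\to\infty$. Taking $U_1=U_2$, we see that the limits \eqref{defP} exist.
They form a $*$-representation, which is nondegenerate by \eqref{ball}. This
defines $P$.

For $g\in C_0^\infty(X)$ the derivatives of $g(x/t)$ tend to zero, so
$\|g(P)\psi\|_{\Hc^2}\leq C\|g\|_\infty\|\psi\|_{\Hc^2}$. Letting $g$
decrease to $\1_K$ we find that $\1_K(P)$ preserves $\Hc^2$, which gives (A).

For (B), the above approximation yields a flat $g$ which equals $1$ near $K$
and is supported in the given neighborhood. On $\Hc_{U_1}(K)$ the factor
$g(x/t)$ may be dropped from \eqref{ds}, and the limit belongs to
$\Hc_{U_2}(K)$. Interchanging the evolutions gives the inverse map.
\end{proof}

Now let $U$ be of type $a$. We apply \eqref{D1} and \eqref{D2} to
$g(y)=r(y^a)$ with $\delta=\frac23$, and denote
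\begin{equation*}
 r_t=t^{2/3}r(x^a/t^{2/3})\,,\qquad B_t=\D r_t\,,\qquad
 C_t=t^{-2/3}\pi\cdot g''\pi\geq0\,.
\end{equation*}
These operators do not depend on $W$. For a pair inside a cluster,
$\n r_t\cdot\n V_{ij}$ vanishes unless $|x_i-x_j|\geq ct^{2/3}$. Thus
\begin{equation}\label{DB}
 \D B_t=C_t+O(t^{-4/3})\,,
\end{equation}
with the remainder estimated in the operator norm. By Lemma \ref{cook}, the
limit $B\psi=\lim U^*B_tU\psi$ exists for $\psi\in\Hc^2$. The operator $B$ is
symmetric and bounded from $\Hc^2$ to $\Hc$. Since $r_t-|x^a|=O(t^{2/3})$,
integration in $t$ gives
\begin{equation}\label{Bx}
 B\psi=\lim_{t\to\infty}t^{-1}U(t)^*|x^a|\psi_t\qquad\text{for}\quad\psi\in\mathcal D\,.
\end{equation}
Let $K\subset X_a$ and $\phi\in\Hc_U(K)$. For each $c>0$ the part of $\phi_t$
in the region $|x^a|\geq ct$ tends to zero. So \eqref{Bx} and \eqref{ball}
give $(\phi,B\psi)=0$ for all $\psi\in\mathcal D$. We conclude that
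\begin{equation}\label{Bzero}
 B_t\phi_t\to0\qquad\text{for}\quad\phi\in\Hc_U(K)\cap\Hc^2\,,\quad K\subset X_a\,.
\end{equation}

\begin{pr}\label{bound}
The quantity $x^a/t$ tends to zero in probability in the state
$e^{-itH^a}\phi$ if and only if $\phi\in\Ran\Pi_a$.
\end{pr}
\begin{proof}
All the preceding arguments apply to $H^a$ on $L^2(X^a;E)$, with the
partitions finer than $a$. We may therefore use the notation of the full
system, and have to show that $\ker P$ is the pure point subspace of $H$.
Eigenvectors clearly belong to $\ker P$, and $\ker P$ is invariant under
$e^{-isH}$.

Let $A=\frac12(x\cdot p+p\cdot x)$. By Appendix \ref{appm}, each real number
outside a countable set lies in a bounded open interval $J$ on which
\begin{equation}\label{mourre}
 \1_J(H)\,i[H,A]\,\1_J(H)\geq c\,\1_J(H)\,,\qquad c>0\,.
\end{equation}
Let $\psi=f(H)\phi$ with $f\in C_0^\infty(J)$ and $\phi\in\mathcal D$. Then
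$\psi\in\mathcal D$, and the second derivative of $\||x|\psi_t\|^2$ is
$2(\psi_t,i[H,A]\psi_t)\geq2c\|\psi\|^2$. By \eqref{Bx},
$\|B\psi\|^2\geq c\|\psi\|^2$. This extends by continuity to all
$\psi\in\Ran\1_J(H)$. Comparing with \eqref{Bzero}, we see that $\1_J(H)$
vanishes on $\ker P$. So the spectral measure of any vector in $\ker P$ is
carried by a countable set.
\end{proof}

\section{Size of the clusters}\label{size}

For $K\subset X_a$, the clusters in a state from $\Hc_U(K)$ have size $o(t)$.
To neglect the variation of a Coulomb field across them we need a gain of a
power of $t$. Following \cite{der93}, we obtain it from the almost
monotonicity of $B_t$.

Fix a real function $f$ with Fourier transform in $C_0^\infty(\mR)$ and
$\int f^2=1$. Let $F(s)=\int_{-\infty}^sf^2$, and note that $F(0)>0$. We put
\begin{equation*}
 \zeta=\la^2B_t-\la\,,\qquad1\leq\la\leq t^{1/24}\,,
\end{equation*}
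so that $F(\zeta)$ is a smoothed projection onto $B_t\geq1/\la$. The
following commutator estimates are proved in Appendix \ref{appc}.

\begin{lem}\label{expan}
(i) The operators $F(\zeta)$ and $f(\zeta)$ are uniformly bounded on $\Hc$
and on $\Hc^1$. If $k$ is a function with $k'\in C_0^\infty(\mR)$ and
$L\geq1$, their commutators with $k(r_t/L)$ are $O(\la^2/L)$ on both spaces.

(ii) If $\la$ is kept constant, then, as forms on $\Hc^2$,
\begin{equation*}
 \D F(\zeta)=\la^2f(\zeta)C_tf(\zeta)+O(\la^4t^{-4/3})\,.
\end{equation*}
\end{lem}

\begin{pr}\label{point}
Let $U_1$ and $U_2$ be evolutions of the same type $a$, with
\begin{equation}\label{W12}
 |W_1-W_2|\leq C\big(t^{-1-\ep}+t^{-2}|x^a|\big)\,,
\end{equation}
and let $K\subset X_a$ be compact. Then $U_2(t)^*U_1(t)$ converges strongly
on $\Hc_{U_1}(K)$ to a unitary map onto $\Hc_{U_2}(K)$.
\end{pr}
\begin{proof}
Denote by $F_t$ the operator $F(\zeta)$ with $\la=t^{1/24}$. Let $\chi$ be
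equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $\chi'=-k^2$
for a real $k\in C_0^\infty((1,2))$. We also put $\tilde k(s)=s^{1/2}k(s)$.
These three functions are always evaluated at $r_t/L$. For $L=Rt^\nu$ we have
\begin{equation}\label{Dchi}
 \D\chi=\nu t^{-1}\tilde k^2-L^{-1}kB_tk\,.
\end{equation}

(i) We first show that for $\psi\in\Hc_{U_1}(K)\cap\Hc^2$
\begin{equation}\label{local}
 F_t\psi_t\to0\,,\qquad\big(1-\chi(r_t/t^{0.98})\big)\psi_t\to0\,.
\end{equation}
Fix $\la=T^{1/24}$ and integrate Lemma \ref{expan} (ii) from $T$ to infinity.
By \eqref{Bzero}, the expectation of $F(\zeta)$ tends to
$F(-\la)\|\psi\|^2$. Since $C_t\geq0$, we obtain
\begin{equation*}
 \|F_T\psi_T\|^2\leq(\psi_T,F_T\psi_T)\leq F(-\la)\|\psi\|^2+C\la^4T^{-1/3}\leq CT^{-1/6}\,.
\end{equation*}
Now take $L=Rt^{0.97}$ with $R\geq1$. By Lemma \ref{expan} (i),
$\|F_tk\psi_t\|\leq Ct^{-1/12}$ as well. The spectral projection of $B_t$
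onto $[t^{-1/24},\infty)$ is bounded by $F_t/F(0)$, so
\begin{equation*}
 (k\psi_t,B_tk\psi_t)\leq t^{-1/24}\|k\psi_t\|^2+C\|B_tk\psi_t\|\,\|F_tk\psi_t\|\leq Ct^{-1/24}\,.
\end{equation*}
By \eqref{Dchi}, the derivative of $(\psi_t,\chi\psi_t)$ is at least
$-CR^{-1}t^{-1.01}$. Hence $(\psi_t,\chi\psi_t)\to\|\psi\|^2$ as
$R\to\infty$, uniformly in $t\geq1$. This implies \eqref{local}.

(ii) From now on $\la=t^{1/24}$ and $L=t^{0.98}$. We claim that for
$\Phi=(1-F_t)\chi$ the derivative $\D\Phi$ is integrable for every evolution
of type $a$. By Lemma \ref{expan} (ii),
\begin{equation}\label{DF}
 \D F_t=S_1^*S_1+\frac{(2\zeta+\la)f(\zeta)^2}{24\,t}+O(t^{-7/6})\,,\qquad
 S_1=\la t^{-1/3}(g'')^{1/2}\pi f(\zeta)\,.
\end{equation}
As $f$ decays rapidly, the part of the second term with $|\zeta|>\la/4$ is
negligible. The rest of this term is $S_2^*\beta S_2$, where
$S_2=(\la/t)^{1/2}f(\zeta)$ and $\beta$ is a bounded function of $\zeta$.
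Up to a negligible term it is at least $S_2^*S_2/48$. By Lemma \ref{cook}
(i), $S_1$ and $S_2$ are smooth. We multiply \eqref{DF} by $\chi$ from the
right, and commute $\chi$ through $S_1$ and $S_2$ by Lemma \ref{expan} (i).
The errors are $O(\la^4t^{-2/3}L^{-1})$, hence negligible. So
$(\D F_t)\chi$ is integrable.

Next, \eqref{Dchi} and Lemma \ref{expan} (i) give
\begin{equation*}
 (1-F_t)\D\chi=0.98\,t^{-1}\tilde k(1-F_t)\tilde k+L^{-1}k(F_t-1)B_tk+O(\la^2L^{-2})\,.
\end{equation*}
For all real $s$ we have $(F(\la^2s-\la)-1)s\geq-C/\la$. This is clear for
$s\leq2/\la$, and for larger $s$ it follows from the decay of $1-F$. Since
$(\la L)^{-1}\leq t^{-1.02}$, the form $(1-F_t)\D\chi$ equals $S_3^*S_3$ up
to a negligible term, where
\begin{equation*}
 S_3=\Big((0.98/t)^{1/2}(1-F_t)^{1/2}\tilde k\,,\ L^{-1/2}[(F_t-1)B_t]_+^{1/2}k\Big)\,.
\end{equation*}
Lemma \ref{cook} (i), applied to $\Phi$, shows that $S_3$ is smooth. This
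proves the claim.

(iii) The operators $S_j$ do not depend on $W$. On the support of $\chi$ we
have $|x^a|\leq2L$, so $\Phi(W_2-W_1)$ is negligible by \eqref{W12}. By Lemma
\ref{cook} (ii), $U_2^*\Phi U_1\psi$ converges for $\psi\in\Hc^2$. For the
vectors considered in (i) the factor $\Phi$ may be dropped, by \eqref{local}.
They are dense in $\Hc_{U_1}(K)$ by Proposition \ref{vel} (A). The limit
belongs to $\Hc_{U_2}(K)$, and the situation is symmetric in the two
evolutions.
\end{proof}

\section{Scattering}\label{scattering}

It remains to describe the motion of point clusters. The next lemma does not
diagonalize the potential, so eigenvalue crossings play no role.

\begin{lem}\label{dollard}
Let $w$ be a smooth, compactly supported hermitian matrix function on $X_a$.
Let $u(t)$ be the propagator of $\frac12p_a^2+t^{-1}w(x_a/t)$, and
$u_0(t)=e^{-itp_a^2/2}\,t^{-iw(p_a)}$. Then $u(t)^*u_0(t)$ converges strongly
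to a unitary operator. Moreover,
\begin{equation}\label{vel0}
 \slim_{t\to\infty}u_0(t)^*g(x_a/t)u_0(t)=g(p_a)
\end{equation}
for scalar $g\in C_0^\infty(X_a)$.
\end{lem}
\begin{proof}
We omit the index $a$. The evolutions $e^{itp^2/2}u(t)$ and
$e^{itp^2/2}u_0(t)$ have the generators $t^{-1}w(p+x/t)$ and $t^{-1}w(p)$.
The commutators of these generators with $x$ are $O(t^{-1})$. So along either
evolution $\|\langle x\rangle\phi_t\|\leq C(1+\log t)$, if this norm is
finite initially. Writing $w$ as a Fourier integral and using the Weyl
relations we find
\begin{equation}\label{weyl}
 \big\|[w(p+x/t)-w(p)]\phi\big\|\leq Ct^{-1}\|\langle x\rangle\phi\|\,.
\end{equation}
The difference of the generators is therefore $O(t^{-2}(1+\log t))$ along a
dense set of orbits of each evolution. By Cook's argument both $u^*u_0$ and
$u_0^*u$ converge strongly. Formula \eqref{vel0} follows from \eqref{weyl}
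with $g$ in place of $w$.
\end{proof}

\begin{thm}\label{main}
Let Assumptions \ref{decay} and \ref{cons} be satisfied. Then:
\begin{itemize}
\item[(A)] For each partition $a$ the limits
\begin{equation*}
 \W_a^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_a}\,|t|^{\mp iI_a(p_a)}\,\Pi_a
\end{equation*}
exist. They are isometric on $\Ran\Pi_a$, and $e^{-isH}\W_a^\pm=\W_a^\pm e^{-isH_a}$.
\item[(B)] For either sign, $\Hc=\bigoplus_a\Ran\W_a^\pm$.
\item[(C)] For each $\psi\in\Hc$ and each pair $i\neq j$,
\begin{equation}\label{clust}
 \lim_{R\to\infty}\limsup_{t\to\infty}
 \big\|\1(R\leq|x_i-x_j|\leq t/R)\,e^{-itH}\psi\big\|=0\,.
\end{equation}
\end{itemize}
\end{thm}
\begin{proof}
We consider $t\to+\infty$. The other case follows by complex conjugation,
which preserves both assumptions. Let $U$ and $P$ refer to $H$. We shall show
that $\W_a^+$ exists and that
\begin{equation}\label{range}
 \Ran\W_a^+=\Ran\1_{Z_a}(P)\,.
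\end{equation}
As the sets $Z_a$ partition $X$, this gives (B). For the one-cluster
partition, \eqref{range} is Proposition \ref{bound}.

For any other $a$, take a compact $K\subset Z_a$ and a real
$g\in C_0^\infty(Y_a)$ equal to $1$ near $K$. Let $w$ be the restriction of
$gI_a$ to $X_a$. Define two evolutions $U_1$, $U_2$ of type $a$ by
\begin{equation*}
 W_1=g(x/t)\sum_{(ij)\not\subset a}V_{ij}\,,\qquad W_2=t^{-1}w(x_a/t)\,.
\end{equation*}
By Assumption \ref{decay}, $W_1=t^{-1}(gI_a)(x/t)+O(t^{-1-\ep})$, so
\eqref{W12} holds. Propositions \ref{vel} (B) and \ref{point} show that
$U^*U_2$ converges on $\Hc_{U_2}(K)$ to a unitary map onto $\Hc_U(K)$.

At this point we use charge conservation. By \eqref{comm}, the values of $w$
commute with $H^a$. Hence $U_2(t)=e^{-i(t-1)H^a}u(t)$, and the two factors
commute. By Lemma \ref{dollard}, the orbits of $U_2$ are asymptotic to the
orbits
\begin{equation}\label{orbit}
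 e^{-itH^a}u_0(t)\phi=e^{-itH_a}\,t^{-iw(p_a)}\phi\,,\qquad\phi\in\Hc\,,
\end{equation}
and the correspondence is unitary. Now $x^a$ commutes with $u_0(t)$, and
$x_a$ commutes with $H^a$. So by Proposition \ref{bound} and \eqref{vel0},
$x/t$ approaches $K$ along \eqref{orbit} if and only if
$\phi\in\Ran\1_K(p_a)\Pi_a$. For such $\phi$ we may replace $w$ by $I_a$.
Thus $\W_a^+$ exists on this subspace, and maps it isometrically onto
$\Hc_U(K)$. We let $K$ exhaust $Z_a$, which has full measure in $X_a$, and
obtain the existence of $\W_a^+$ together with \eqref{range}. The
intertwining relation holds because $(1+s/t)^{-iI_a(p_a)}\to\1$ strongly.

It suffices to check (C) for $\psi\in\Ran\W_a^+$. For a pair inside a cluster
it holds because an orbit of $e^{-itH^a}$ in $\Ran\Pi_a$ is precompact. For
the other pairs it follows from \eqref{range}.
\end{proof}

\section{Non-conserved charges and a new channel}\label{newch}

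Property \eqref{clust} says that two particles either stay together or
separate with a nonzero velocity. It expresses completeness without reference
to a particular choice of the modified free dynamics. We now show that it can
fail without Assumption \ref{cons}.

The construction uses two scalar potentials $v_0$, $v_1$, whose index is read
modulo $2$. Each of them divides space into concentric cells separated by
barriers, and the barriers of one lie in the middle of the cells of the
other. The proof of the following lemma is in Appendix \ref{appv}.

\begin{lem}\label{cells}
There are real radial functions $v_0,v_1\in C^\infty(\mR^3)$, a number $b>0$,
and functions $\vph_n,d_n\in C_0^\infty(\mR^3)$, defined for all large
integers $n$, such that:
\begin{itemize}
\item[(A)] $v_j(z)\geq-C|z|^{-2}$, and
 $|\p^\alpha v_j(z)|\leq C_\alpha\langle z\rangle^{-2-|\alpha|}\log^{16+4|\alpha|}(2+|z|)$;
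\item[(B)] $\vph_n$ is supported in $\big|\log|z|-n\big|\leq1$, and
\begin{equation*}
 \|\vph_n\|=1\,,\qquad\|(-\Delta+v_n)\vph_n\|\leq Ce^{-n^4/4}\,;
\end{equation*}
\item[(C)] $d_n$ is supported in $\big|\log|z|-n\big|\leq2$, and
\begin{equation*}
 \|d_n\|\leq Ce^{2n}\,,\qquad
 \big\|(-\Delta+v_{n+1})d_n-\vph_n+b(\vph_{n-1}+\vph_{n+1})\big\|\leq Cn^{-3/2}\,.
\end{equation*}
\end{itemize}
\end{lem}

\begin{thm}\label{fail}
Let $N=3$, with arbitrary masses, and let $V_{13}$, $V_{23}$ satisfy
Assumption \ref{decay}. Let $\La_0$ be an orthogonal projection in
$E_1\otimes E_2$ which does not commute with $Q_{13}+Q_{23}$. Put
$\La_1=\1-\La_0$ and
\begin{equation*}
 V_{12}=\frac1{2m}(v_0\La_0+v_1\La_1)\,,\qquad m=\frac{m_1m_2}{m_1+m_2}\,.
\end{equation*}
Then there is a closed infinite-dimensional subspace $\Hc_*\subset\Hc$ such
that
\begin{equation}\label{slow}
 \lim_{t\to\infty}\big\|\1(R\leq|x_1-x_2|\leq t^{1/4})\,e^{-itH}\psi\big\|=\|\psi\|
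\end{equation}
for all $\psi\in\Hc_*$ and all $R$. In particular, \eqref{clust} fails.
\end{thm}
\begin{proof}
Let $a$ be the partition $\{1,2\},\{3\}$. We write $z=x_1-x_2$, $y=x_a$ and
$h=H^a=-\frac1{2m}\Delta_z+V_{12}$. Then $I_a(y)=M/|y|$, where $M$ is a
positive multiple of $Q_{13}+Q_{23}$. We split $M=M'+M''$, with
$M'=\La_0M\La_0+\La_1M\La_1$. By hypothesis $M''\neq0$. The index of $\La_n$
is read modulo $2$.

(i) The hopping between the cells will be governed by the equation
\begin{equation}\label{hop}
 i\p_sc_n=M'c_n+bM''(c_{n-1}+c_{n+1})\,,\qquad c_n\in\La_nE\,.
\end{equation}
By Rellich's theorem, the eigenvalues and normalized eigenvectors of
$M'+\tau M''$ may be chosen analytic in $\tau\in\mR$. The eigenvalues are not
all constant, since $\tr(M'+\tau M'')^2=\tr M'^2+\tau^2\tr M''^2$. Putting
$\tau=2b\cos\vth$, we obtain analytic functions with
\begin{equation*}
 (M'+2b\cos\vth\,M'')\,\mathrm e(\vth)=\mu(\vth)\,\mathrm e(\vth)\,,\qquad|\mathrm e(\vth)|=1\,,
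\end{equation*}
where $\mu$ is even and not constant. Choose an open interval $J$, of length
less than $\pi$, on which $\mu'>0$. Let
\begin{equation*}
 \mathcal O=\{(\eta,\vth)\in X_a\times J\mid4\mu'(\vth)<|\eta|\}\,.
\end{equation*}
For $\alpha\in C_0^\infty(\mathcal O)$ we define
\begin{equation*}
 c_n=\pi^{-1/2}\int\alpha(\eta,\vth)\,e^{i(n\vth-s\mu(\vth))}\La_n\mathrm e(\vth)\,d\vth\,,
 \qquad s=\frac{\log t}{|\eta|}\,.
\end{equation*}
This sequence solves \eqref{hop}. Parseval's identity, applied separately to
even and odd $n$, gives $\sum|c_n|^2=\int|\alpha|^2d\vth$.

The phase is stationary when $n/\log t=\mu'(\vth)/|\eta|$. By integration by
parts, there is a compact subinterval of $(0,\frac14)$ such that for
$n/\log t$ outside it $|c_n|\leq C_k(|n|+\log t)^{-k}$, for all $k$. Let
$\kappa\in C_0^\infty((0,\frac14))$ be equal to $1$ in a neighborhood of this
subinterval.

(ii) For large $t$ we put
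\begin{equation*}
 \phi(t,\eta)=\sum_n\kappa\Big(\frac n{\log t}\Big)
 \Big[\vph_nc_n-\frac{2m}{t|\eta|}\,d_nM''c_n\Big]\in L^2(\mR^3;E)\,.
\end{equation*}
This function is supported in $t^c\leq|z|\leq t^{1/4}$ for some $c>0$. The
vectors $\vph_nc_n$ are mutually orthogonal: those of equal parity have
essentially disjoint supports, and those of opposite parity have orthogonal
values. The supports of the $d_n$ have bounded overlap, and
$\|d_n\|\leq Ct^{1/2}$ in the sum. Consequently
\begin{equation}\label{norm}
 \|\phi(t,\eta)\|^2\to\int|\alpha(\eta,\vth)|^2d\vth\,,\qquad
 \|\Delta_\eta\phi(t,\eta)\|\leq C\log^2t\,.
\end{equation}
Here and below the estimates are uniform in $\eta$.

Since $M''c_n\in\La_{n+1}E$, Lemma \ref{cells} (C) gives
\begin{equation}\label{step}
 M\vph_nc_n-2m\,h\,d_nM''c_n=\vph_nM'c_n+b(\vph_{n-1}+\vph_{n+1})M''c_n+O(n^{-3/2}|c_n|)\,.
\end{equation}
We apply $i\p_t-h-M/(t|\eta|)$ to $\phi$. The main terms cancel by
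\eqref{hop} and \eqref{step}. Four kinds of terms remain.
\begin{itemize}
\item[(a)] Derivatives and differences of $\kappa$ contribute
 $O(t^{-1}\log^{-2}t)$, by the decay of $c_n$.
\item[(b)] The terms $h\vph_nc_n$ contribute $O(t^{-2})$, by Lemma
 \ref{cells} (B), since $n\geq c\log t$.
\item[(c)] The remainders in \eqref{step} have supports of bounded overlap,
 and contribute $O(t^{-1}\log^{-3/2}t)$.
\item[(d)] The action of $i\p_t-M/(t|\eta|)$ on the terms with $d_n$
 contributes $O(t^{-3/2})$.
\end{itemize}
Thus
\begin{equation}\label{approx}
 \Big\|\Big(i\p_t-h-\frac M{t|\eta|}\Big)\phi\Big\|\leq Ct^{-1}\log^{-3/2}t\,.
\end{equation}

(iii) Let $\Psi(t)=t^{-3/2}e^{i|y|^2/2t}\phi(t,y/t)$. This change of
variables is unitary, and transforms $i\p_t-\frac12p_a^2$ into
$i\p_t+\frac12t^{-2}\Delta_\eta$. On the support of $\Psi(t)$ the distance
$|y|$ is comparable with $t$ and $|z|\leq t^{1/4}$, so
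\begin{equation*}
 V_{13}+V_{23}=M/|y|+O(t^{-1-\ep}+t^{-7/4})\,.
\end{equation*}
Together with \eqref{norm} and \eqref{approx}, this shows that
$\|(i\p_t-H)\Psi(t)\|$ is integrable at infinity. Hence
$\W_*\alpha=\lim e^{itH}\Psi(t)$ exists. The limit does not depend on
$\kappa$, so it is linear in $\alpha$, and $\|\W_*\alpha\|=\|\alpha\|$ by
\eqref{norm}. The vector $\W_*\alpha$ satisfies \eqref{slow}, by the support
property of $\phi$. We extend $\W_*$ to an isometry on $L^2(\mathcal O)$ and
take $\Hc_*=\Ran\W_*$. Property \eqref{slow} is preserved under norm limits.
\end{proof}

The new states cannot be attributed to a bound channel with a degenerate
energy level. Indeed, $h$ has no positive eigenvalues, since its radial
potentials are integrable. By the lower bound in Lemma \ref{cells} (A), only
finitely many angular momenta admit eigenvalues $\leq0$. So every eigenspace
of $h$ is finite-dimensional, and by \eqref{slow} the projection of
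$e^{-itH}\psi$ onto it tends to zero.

\section{Discussion}\label{disc}

We comment on two points:
\begin{itemize}
\item[(i)] the sense in which the two theorems are sharp;
\item[(ii)] the cases which they leave open.
\end{itemize}

As for the first, Theorem \ref{main} with $Q_{ij}=0$ gives completeness for
all smooth matrix potentials which are symbols of order $-\mu$, $\mu>1$. In
Theorem \ref{fail} one may take $V_{i3}=Q_{i3}/\langle z\rangle$, so that all
potentials are symbols of order $-1$. Hence completeness holds in the whole
class of matrix symbols of order $-\mu$ if and only if $\mu>1$.

The role of conservation is seen in the following family. Let the first
particle have spin $\frac12$, with Pauli matrices $\sigma$, and let the other
two be spinless. For unit vectors $\mathbf k$ and $\mathbf n$, put
$V_{13}=\mathbf k\cdot\sigma/|z|$, $V_{23}=0$, and define $V_{12}$ as in
Theorem \ref{fail} with $\La_0=\frac12(\1+\mathbf n\cdot\sigma)$. If
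$\mathbf n=\pm\mathbf k$, Assumption \ref{cons} holds and the system is
complete. For every other $\mathbf n$, however close to $\mathbf k$, it is
not.

Invariance under a symmetry group cannot replace Assumption \ref{cons}. Take
three particles of spin $\frac12$, with $V_{13}=\sigma_1\cdot\sigma_3/|z|$,
$V_{23}=0$, and let $\La_0$ be the singlet projection of the pair $(12)$. All
forces are then central and invariant under spin rotations, and Theorem
\ref{fail} applies.

As for the second point, we do not claim that Assumption \ref{cons} is
necessary for each individual system. Our counterexample uses a specially
designed pair potential with $Q_{12}=0$. We have not decided whether
completeness can fail when all potentials are exactly $Q_{ij}/|z|$. For
conserved charges one may also expect Theorem \ref{main} to extend to tails
$Q_{ij}|z|^{-\mu}$ with $\mu>\sqrt3-1$. This would need the sharp form of the
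argument in Section \ref{size}, which we have not carried out.

\appendix

\section{The function $r$}\label{appr}

We prove Lemma \ref{graf} by the construction of Graf \cite{gra90}, in the
form used in \cite{der93,dg97}. Fix a large number $\Theta$. Let $\rho_a$ be
independent random variables with smooth densities, supported in
$[\Theta^{\dim X^a},2\Theta^{\dim X^a}]$. Define
\begin{equation*}
 r(x)=\mathbb E\max_a(|x_a|^2+\rho_a)^{1/2}=\mathbb E\,(|x|^2+\ell(x))^{1/2}\,,\qquad
 \ell(x)=\max_a(\rho_a-|x^a|^2)\,.
\end{equation*}
The first expression is convex. The partition into single particles has
$x^a=0$, so $1\leq\ell\leq C$.

The distribution function of $\ell(x)$ is
$s\mapsto\prod_a\mathbb P(\rho_a\leq s+|x^a|^2)$. Each factor is smooth, and
equals $1$ for large $|x^a|$. So the density $\varpi(x,s)$ of $\ell(x)$ is
bounded, together with all its derivatives $\p^\alpha(x\cdot\n)^k$. Statement
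(A) follows from
\begin{equation*}
 r(x)-\langle x\rangle=\int_1^C\big[(|x|^2+s)^{1/2}-\langle x\rangle\big]\varpi(x,s)\,ds\,.
\end{equation*}

Let $|x^b|\leq1$, and let the maximum be attained at $a$. Then
$|x^a|^2\leq\rho_a$. Suppose that $X_a\not\subset X_b$, and let $c$ be the
partition with $X_c=X_a\cap X_b$. Then $\rho_c\geq\Theta\rho_a/2$, while
$|x^c|^2\leq C_0(|x^a|^2+|x^b|^2)\leq2C_0\rho_a$, with $C_0$ depending only
on the subspaces. For large $\Theta$ this gives $\rho_c-|x^c|^2>\rho_a$, a
contradiction. So for $|x^b|\leq1$ only the partitions with $X_a\subset X_b$
contribute. For them $x_a$ depends only on $x_b$, which proves (B).

Finally, let $y\in Z_b$. If $X_a$ is a proper subspace of $X_b$, then
$y^a\neq0$. So for large $\la$ such an $a$ does not contribute near $\la y$,
and there $r(x)=\mathbb E(|x_b|^2+\rho_b)^{1/2}$. This proves (C).

\section{Mourre estimate}\label{appm}

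We check that the usual induction for the estimate \eqref{mourre}
\cite{mou81,pss81} applies to matrix potentials. We use three abstract facts.
For a self-adjoint operator $H$ of class $C^1(A)$, let $\varrho_H(\nu)$ be
the supremum of the real numbers $c$ for which the inequality in
\eqref{mourre} holds on some open interval $J\ni\nu$. Let
$\tilde\varrho_H(\nu)$ be defined in the same way, with a compact error
allowed. Then (see \cite{abg96}, Sections 7.2 and 8.3):
\begin{itemize}
\item[(a)] $\varrho_H$ is lower semicontinuous.
\item[(b)] $\varrho_H(\nu)=\tilde\varrho_H(\nu)$, unless $\nu$ is an
 eigenvalue and $\tilde\varrho_H(\nu)>0$, in which case $\varrho_H(\nu)=0$.
\item[(c)] If $H$ is the tensor sum of two operators $H_1$, $H_2$ bounded
 from below, and $A$ is the tensor sum of their conjugate operators, then
 $\varrho_H(\nu)=\inf_{\nu_1+\nu_2=\nu}[\varrho_{H_1}(\nu_1)+\varrho_{H_2}(\nu_2)]$.
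\end{itemize}

In our case dilations preserve $\Hc^2$, and
$i[H,A]=p^2-\sum(z\cdot\n V_{ij})(x_i-x_j)$. By Assumption \ref{decay}, both
$V_{ij}$ and $z\cdot\n V_{ij}$ are compact relative to the Laplacian on
$\mR^3$. In particular $H$ is of class $C^1(A)$, and similarly for the
subsystems.

We claim that $\varrho_{H^a}\geq0$, with equality only on a countable set.
This is trivial if $X^a=\{0\}$. We write the induction step for the full
system. If $a$ has at least two clusters, then by (c)
\begin{equation*}
 \varrho_{H_a}(\nu)=\inf_{s\geq0}\,[\varrho_{H^a}(\nu-s)+2s]\geq0\,.
\end{equation*}
By (a), this is positive whenever $\varrho_{H^a}(\nu)>0$. The sets $Y_a$ for
these $a$ cover the unit sphere. Choose real smooth scalar functions $j_a$
with $\sum j_a^2=1$, which for $|x|\geq1$ are homogeneous of degree zero and
supported in $Y_a$. For $f\in C_0^\infty(\mR)$ we have, modulo compact
operators,
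\begin{equation*}
 f(H)i[H,A]f(H)=\sum_aj_af(H_a)i[H_a,A]f(H_a)j_a\,,\qquad
 f(H)^2=\sum_aj_af(H_a)^2j_a\,.
\end{equation*}
Indeed, the derivatives of $j_a$ vanish at infinity, and so do the
intercluster potentials and their virials on the support of $j_a$. Hence
$\tilde\varrho_H\geq\min_a\varrho_{H_a}$. The claim now follows from (b),
because $H$ has at most countably many eigenvalues.

\section{Functions of $B_t$}\label{appc}

Here we prove Lemma \ref{expan}. By \eqref{D1}, $B_t$ is the sum of a bounded
smooth function and the generator of the unitary flow of the vector field
$\n r_t$. All derivatives of its coefficients are $O(t^{-2/3})$. So
$e^{i\sigma B_t}$ is bounded on $\Hc^j$, $|j|\leq2$, uniformly for
$|\sigma|\leq Ct^{2/3}$. We write
\begin{equation}\label{four}
 f(\zeta)=\int\hat f(s)e^{is\zeta}ds\,,\qquad
 F(\zeta)=F(0)+\int\widehat{f^2}(s)\,\frac{e^{is\zeta}-1}{is}\,ds\,.
\end{equation}
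Both integrals run over a bounded interval, so they involve $e^{i\sigma B_t}$
only for $|\sigma|\leq C\la^2$. We use the formula
\begin{equation}\label{duh}
 [e^{i\sigma B_t},T]=i\int_0^\sigma e^{i\tau B_t}[B_t,T]e^{i(\sigma-\tau)B_t}d\tau\,.
\end{equation}
The commutator $[B_t,p]$ is $O(t^{-2/3})$ from $\Hc^1$ to $\Hc$. The
commutator $[B_t,k(r_t/L)]$ is a function which is $O(L^{-1})$ together with
its gradient. Inserting \eqref{duh} into \eqref{four} we obtain (i).

The operator $t^{2/3}C_t$ is a scalar differential operator of second order.
Its coefficients are bounded, and their derivatives are $O(t^{-2/3})$. Hence
$[B_t,C_t]=O(t^{-4/3})$ from $\Hc^2$ to $\Hc$. By \eqref{DB} and \eqref{duh},
\begin{equation*}
 \D e^{i\sigma B_t}=i\int_0^\sigma e^{i\tau B_t}(\D B_t)e^{i(\sigma-\tau)B_t}d\tau
 =i\sigma e^{i\sigma B_t}C_t+O\big((|\sigma|+\sigma^2)t^{-4/3}\big)\,.
\end{equation*}
With \eqref{four} this gives
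$\D F(\zeta)=\la^2f(\zeta)^2C_t+O(\la^4t^{-4/3})$. Since also
$[f(\zeta),C_t]=O(\la^2t^{-4/3})$, statement (ii) follows.

\section{Cells}\label{appv}

We prove Lemma \ref{cells}. Let $\w(\xi)=c_0\exp(-1/(1-\xi^2))$ on $(-1,1)$,
extended by zero, with $c_0>0$. Put $q=\w''/\w$. This function is bounded
from below, and $|q^{(k)}|\leq C_k(1-\xi^2)^{-4-k}$. Let $\theta$ be a smooth
function with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. With $\theta_n(\xi)=\theta(n^4(1-\xi^2))$ we define
\begin{equation*}
 v_j(z)=|z|^{-2}\sum_{n\geq2,\ n\equiv j\,(2)}\big[(q-\tfrac14)\theta_n\big](\log|z|-n)\,.
\end{equation*}
The terms have disjoint supports, and (A) is immediate.

For a function $u$ supported in $[-1,1]$, let
$T_nu=e^{-n}|z|^{-1/2}u(\log|z|-n)$. Then
$\|T_nu\|^2=4\pi\int|u|^2e^{2\xi}d\xi$, and
\begin{equation}\label{Tn}
 (-\Delta+v_n)T_nu=e^{-2n}T_n\Big[e^{-2\xi}\big(-u''+qu-(1-\theta_n)(q-\tfrac14)u\big)\Big]\,.
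\end{equation}
Put $\vph_n=T_n\w$, with $c_0$ chosen so that $\|\vph_n\|=1$. By scaling,
$b=(\vph_n,\vph_{n+1})$ is positive and independent of $n$. On the support of
$1-\theta_n$ we have
\begin{equation}\label{tail}
 |q-\tfrac14|\,\w\leq C\w^{1/2}\leq Ce^{-n^4/4}\,,
\end{equation}
so \eqref{Tn} gives (B).

For (C) we write
\begin{equation*}
 \vph_n-b(\vph_{n-1}+\vph_{n+1})=\sum_\pm T_{n\pm1}(e^{-2\xi}\gamma^\pm)\,.
\end{equation*}
The functions $\gamma^\pm$ are bounded and smooth on $(-1,1)$, and do not
depend on $n$. By the choice of $b$, $\int\gamma^\pm\w\,d\xi=0$. We multiply
$\gamma^\pm$ by $\theta(n^3(1-\xi^2))$, and restore the orthogonality to $\w$
by subtracting a multiple, of size $O(n^{-3})$, of a fixed nonnegative bump
function. The resulting functions $\gamma_n^\pm$ are uniformly bounded, and
$\|\gamma_n^\pm-\gamma^\pm\|\leq Cn^{-3/2}$. The equation
$-u''+qu=\gamma_n^\pm$ is solved by
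\begin{equation*}
 u_n^\pm(\xi)=\w(\xi)\int_0^\xi\w(\xi')^{-2}\int_{\xi'}^1\gamma_n^\pm\w\,d\xi''\,d\xi'\,.
\end{equation*}
By the orthogonality, and because $\w$ decreases with $|\xi|$, the inner
integral is bounded by $C\w(\xi')$. It vanishes if $1-\xi'^2\leq n^{-3}$.
Hence $u_n^\pm$ is a multiple of $\w$ near each endpoint, so that it extends
smoothly by zero, and
\begin{equation*}
 |u_n^\pm|\leq C\min\big(1,e^{n^3}\w\big)\,.
\end{equation*}
We put $d_n=\sum_\pm e^{2(n\pm1)}T_{n\pm1}u_n^\pm$. By \eqref{tail}, the term
with the cutoff in \eqref{Tn} contributes $O(e^{n^3-(n-1)^4/4})$. This proves
(C).

\end{document}
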